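\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{question}{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\head}{\operatorname{head}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\Prune}{\textnormal{\texttt{Prune}}}
\newcommand{\After}{\textnormal{\texttt{After}}}
\newcommand{\Before}{\textnormal{\texttt{Before}}}
\newcommand{\nrm}[1]{\lVert #1\rVert}

\newcommand{\ThmSparse}{For every $\eps\in(0,1]$ and every balance function $f$, a cut of $f$-ratio at most $1+\eps$ times the minimum can be found in a planar digraph deterministically in $O(n\eps^{-6}\log^{15}N)$ time.}
\newcommand{\ThmPairs}{For every $\eps\in(0,1]$, a randomized algorithm computes, in $O(n\eps^{-3}\log^{9}N)$ time, an ordering $v_1,\dots,v_n$ of the vertices of a planar digraph and numbers $h_1,\dots,h_{n-1}$ such that, with probability at least $1-1/N$, all $i<j$ satisfy
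\[\kappa(v_i,v_j)\le\min\{h_i,\dots,h_{j-1}\}\le(1+\eps)\,\kappa(v_i,v_j).\]}

\title{Almost Exact Directed Cuts in Planar Digraphs\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finding a sparse cut is a basic task in graph partitioning. For undirected planar graphs, Abboud, Cohen-Addad, and Klein~[STOC'20] gave a constant-factor approximation that runs in near-linear time. For planar digraphs, where only the arcs leaving a set are paid for, we know of no earlier algorithm with these guarantees.

We give a deterministic $\Ot(n\eps^{-6})$-time $(1+\eps)$-approximation for directed sparsest cut, minimum quotient cut, and conductance in planar digraphs. The same method approximates, for all pairs of vertices at once, the minimum directed cut between the pair in the cheaper of its two directions. This takes $\Ot(n\eps^{-3})$ randomized time and yields a Gomory--Hu-type oracle with constant query time. Both algorithms build on the portal and range-searching approach that An, Kadria, Mulzer, and Roditty~[arXiv'26] developed for the diameter.
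\end{abstract}

\section{Introduction}

The \emph{directed sparsest cut} problem asks for a set of vertices whose outgoing arcs have little capacity compared with the weights of the set and of its complement. Let $c(S)$ be the total capacity of the arcs leaving $S$, and let $w(S)$ be the weight of $S$. The goal is to minimize $c(S)/(w(S)\,w(V\setminus S))$. The \emph{minimum quotient cut} problem uses the denominator $\min\{w(S),w(V\setminus S)\}$ instead.

In general graphs both problems have $O(\sqrt{\log n})$-approximations, in the undirected case~\cite{ARV} and in the directed case~\cite{ACMM}. Lau, Tung, and Wang~\cite{LTW} achieve this ratio for digraphs with $m$ arcs in $O(m^{1+\gamma})$ time, for any fixed $\gamma>0$. A recent preprint shows that every constant ratio is NP-hard, even for undirected graphs~\cite{OAI}.

Planar graphs escape this hardness, because their cuts correspond to cycles of the dual. Rao~\cite{Rao87,Rao92} used the correspondence to approximate the minimum quotient within a factor of $3.5$ in $\Ot(n^2)$ time, and within $O(\log n)$ in $\Ot(n)$ time.\footnote{Capacities and weights are nonnegative integers with totals $C$ and $W$. We set $N=\max\{n,C,W,1/\eps\}$, and $\Ot(\cdot)$ hides factors polylogarithmic in $N$.} Park and Phillips~\cite{PP} showed that the planar problem is weakly NP-hard and solved it exactly in $\Ot(n^2W)$ time. Abboud, Cohen-Addad, and Klein~\cite{ACK} improved the exact bound to $\Ot(n^{3/2}W)$ and gave an $O(1)$-approximation in $\Ot(n)$ time.

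\begin{table}[t]
\centering
\begin{tabular}{llll}
\toprule
Graphs & Approximation & Running time & Reference\\
\midrule
General, directed & $O(\sqrt{\log n})$ & $O(m^{1+\gamma})$ & \cite{LTW}\\
\midrule
Planar, undirected & Exact & $\Ot(n^2W)$ & \cite{PP}\\
 & Exact & $\Ot(n^{3/2}W)$ & \cite{ACK}\\
 & $3.5$ & $\Ot(n^2)$ & \cite{Rao92}\\
 & $O(1)$ & $\Ot(n)$ & \cite{ACK}\\
\midrule
Planar, directed & $1+\eps$ & $\Ot(n\eps^{-6})$ & Theorem~\ref{thm:sparse}\\
\bottomrule
\end{tabular}
\caption{Selected algorithms for minimum quotient cut.}
\label{tab:cuts}
\end{table}

These planar results are stated for undirected graphs (Table~\ref{tab:cuts}). The exact algorithms search the dual for a shortest cycle of each enclosed weight. Such a search also makes sense for digraphs, but it takes $\Ot(n^{5/2})$ time already for unit weights. The fast algorithm of~\cite{ACK} exploits a vertex that is close to the optimal cycle, and in a digraph a short way to the cycle does not give a short way back. This raises the following question.

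\begin{question}\label{q:main}
Can the directed sparsest cut of a planar digraph be approximated within a constant factor, or even within $1+\eps$, in near-linear time?
\end{question}

\paragraph{Our results.}
We settle Question~\ref{q:main} in its stronger form, for a whole family of objectives. A \emph{balance function} is a concave nondecreasing function $f$ on $[0,\infty)$ with $f(0)=0$ and $f(x)>0$ for $x>0$. The \emph{$f$-ratio} of a set $S$ with $0<w(S)<W$ is
\[
c(S)\big/f\bigl(\min\{w(S),w(V\setminus S)\}\bigr).
\]

\begin{theorem}[Sparse cuts]\label{thm:sparse}
\ThmSparse
\end{theorem}

The choice $f(x)=x$ gives the quotient, and it gives the conductance when the weights are the weighted degrees. The choice $f(x)=x(W-x)$, continued as a constant beyond $W/2$, gives the sparsity.

\begin{corollary}[Sparsest cut, quotient, and conductance]\label{cor:three}
Directed sparsest cut, minimum quotient cut, and conductance have deterministic $\Ot(n\eps^{-6})$-time $(1+\eps)$-approximation algorithms in planar digraphs.
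\end{corollary}

We have not tried to optimize the exponents. By weak NP-hardness, the dependence on $1/\eps$ cannot be made polylogarithmic unless $\mathrm P=\mathrm{NP}$.

Our second result concerns all pairs of vertices. Let $\lambda(s,t)$ be the value of a minimum cut from $s$ to $t$. The \emph{two-way connectivity} of the pair is $\kappa(s,t)=\min\{\lambda(s,t),\lambda(t,s)\}$. It is the cheapest way to put $s$ and $t$ in different strongly connected components by deleting arcs.

In undirected planar graphs, a Gomory--Hu tree~\cite{GH} holds all these values and can be built in near-linear time~\cite{BSW}. Digraphs have no cut trees~\cite{Ben}, but the values of $\kappa$ can still be stored in a tree, at the price of $\Ot(n)$ flow computations~\cite{Sch,CH}. For planar digraphs this takes $\Ot(n^2)$ time, as does the all-pairs algorithm of {\L}\k{a}cki, Nussbaum, Sankowski, and Wulff-Nilsen~\cite{LNSW}. With near-linear preprocessing, the oracle of Karczmarz~\cite{Kar} approximates $\lambda(s,t)$, and hence $\kappa(s,t)$, in $\Ot(n^{3/4})$ time per query.

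\begin{theorem}[All-pairs two-way connectivity]\label{thm:pairs}
\ThmPairs
\end{theorem}

A range-minimum table on $h$ then answers each query in constant time. Theorem~\ref{thm:pairs} does not estimate the larger of $\lambda(s,t)$ and $\lambda(t,s)$, and we leave that problem open.

\paragraph{Techniques.}
Our starting point is the algorithm of An, Kadria, Mulzer, and Roditty~\cite{AKMR} for the diameter of planar digraphs. They take all separators from one fixed shortest-path tree and, following Thorup~\cite{Tho}, give each vertex its own portals on the separators. They then subtract root distances, which splits the length of a route into a source term and a destination term. Optimizing over the vertex-dependent portals becomes orthogonal range searching, much as in graphs of bounded treewidth~\cite{CK}.

We apply this idea to the dual. Around a cycle the root distances cancel, so after the subtraction it costs nothing to move forward along a separator. Two pieces of a cycle can be joined whenever their portals appear in the right order, and a range query finds the pieces for which they do.

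Two obstacles remain. First, a shortest path may be rerouted along a separator, but rerouting a cycle changes the weight it encloses. We must therefore allow arbitrarily many visits to each separator. We assemble the cycle in $O(\log n)$ rounds, each of which merges a constant fraction of its pieces by range queries.

Second, the enclosed weight is a sum modulo $W$ with heavy cancellation, so a piece's contribution cannot be rounded relative to its size. Our range trees store two stand-ins for each piece, and the error is small relative to the gap between them. If the gaps have a small sum, so do the errors. Otherwise, switching between the stand-ins produces an almost perfect balance (Lemma~\ref{lem:exchange}).

Several ingredients are classical. Encoding enclosed weight by arc labels comes from the earlier planar algorithms~\cite{PP}, and reweighting by root distances is the usual potential transformation~\cite{Joh}. Approximation schemes for subset sum also choose between two stand-ins~\cite{KMPS,BN}. Theorem~\ref{thm:pairs} borrows the spanning argument behind Horton's cycle-basis algorithm~\cite{Hor} and the idea of sampling from the cycle space~\cite{PT}.

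\paragraph{Related work.}
The global minimum cut of a planar digraph can be found in $O(n\log\log n)$ time~\cite{MNNW}. Patel~\cite{Pat} computes edge expansion exactly in undirected graphs of bounded genus. For sparsest cut with arbitrary demands, a different and harder problem, there is a quasi-polynomial $(2+\eps)$-approximation in undirected planar graphs~\cite{CGKL}. Polylogarithmic approximations are known for its multicut-type directed variants in planar digraphs~\cite{KS,CJ}.

\paragraph{Organization.}
Section~\ref{sec:prelim} sets up the dual and the separators, and Section~\ref{sec:overview} explains the approach informally. The range structure is built in Section~\ref{sec:ds}. Sections~\ref{sec:algo} and~\ref{sec:pairs} prove Theorems~\ref{thm:sparse} and~\ref{thm:pairs}. Appendices~\ref{app:chains} and~\ref{app:duality} contain two deferred proofs.

\section{Preliminaries}\label{sec:prelim}

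Let $G=(V,E)$ be a planar digraph with $n\ge4$ vertices and without loops or parallel arcs. For Theorem~\ref{thm:sparse} we assume that at least two vertices have positive weight. Arithmetic on integers of magnitude $N^{O(1)}$ and comparisons of $f$-ratios take constant time.

For an integer $z$, let $\nrm z$ be the distance from $z$ to the nearest multiple of $W$. Thus $\nrm{w(S)}=\min\{w(S),w(V\setminus S)\}$. All congruences are modulo $W$.

\begin{lemma}\label{lem:average}
Let $f$ be a balance function. Suppose that $u_1,\dots,u_m\ge0$ have sum at most $U$, that $z\equiv z_1+\dots+z_m$, and that $\nrm z>0$. Then some $i$ has $\nrm{z_i}>0$ and $u_i/f(\nrm{z_i})\le U/f(\nrm z)$.
\end{lemma}
\begin{proof}
We have $\nrm z\le\sum_i\nrm{z_i}$. Since $f$ is nondecreasing and, by concavity, subadditive, $f(\nrm z)\le\sum_i f(\nrm{z_i})$. Now average over the indices with $\nrm{z_i}>0$.
\end{proof}

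Ignore directions and extend $G$ to a simple plane triangulation $\bar G$. Each edge $\{u,v\}$ of $\bar G$ has two \emph{darts} $(u,v)$ and $(v,u)$. The capacity $c(u,v)$ of a dart is that of the corresponding arc of $G$, or $0$ if there is no such arc. The \emph{dual digraph} $D$ has a vertex for each face of $\bar G$. For each dart $(u,v)$ it has an arc $(u,v)^*$ of length $c(u,v)$, going from the face on the right of the dart to the face on its left. The digraph $D$ is planar and strongly connected, has $2n-4$ vertices, and has no parallel arcs.

Fix a shortest-path tree $T$ of $D$, directed away from a root $r$, and let $L(x)$ be the distance from $r$ to $x$. For an arc $(u,v)^*$ from $x$ to $y$, define the \emph{reduced length}
\[
\ell\bigl((u,v)^*\bigr)=c(u,v)+L(x)-L(y).
\]
Reduced lengths are integers in $[0,2C]$, they vanish on $T$, and they preserve the length of every closed walk. From now on all lengths, and the distance function $\delta$ of $D$, refer to $\ell$.

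The edges of $\bar G$ not crossed by $T$ form a spanning tree $T^*$ of $\bar G$. Root it at a vertex $v_0$. If $u$ has parent $v$ in $T^*$, assign to $(u,v)^*$ the indicator vector of the subtree of $u$, and to $(v,u)^*$ its negative. Assign the zero vector to all other arcs. The \emph{winding vector} $\omega_Q\in\ZZ^V$ of a walk $Q$ is the sum of the vectors of its arcs, with multiplicity. The \emph{label} of $Q$ is
\[
a(Q)=\sum_{v\in V}w(v)\,\omega_Q(v)\bmod W .
\]
The labels of all arcs are obtained from subtree weights in $O(n)$ time. Arcs of $T$ have length, winding vector, and label zero.

The \emph{level sets} of $Q$ are the sets $\{v:\omega_Q(v)\ge j\}$ for the integers $j$ with $\min\omega_Q<j\le\max\omega_Q$, one for each such $j$. The next lemma is standard, and Appendix~\ref{app:duality} proves it for completeness.

\begin{lemma}[Duality]\label{lem:duality}
\leavevmode
\begin{enumerate}
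\item The level sets $S_1,\dots,S_m$ of a closed walk $Q$ in $D$ satisfy $\sum_i c(S_i)\le\ell(Q)$ and $\sum_i w(S_i)\equiv a(Q)$.
\item For every $S\subseteq V$ there are directed cycles $Q_1,\dots,Q_m$ in $D$ such that $\sum_i\ell(Q_i)=c(S)$ and $\sum_i\omega_{Q_i}-\mathbf 1_S$ is a constant vector. In particular, $\sum_i a(Q_i)\equiv w(S)$.
\end{enumerate}
\end{lemma}

The following result is needed only in Section~\ref{sec:pairs}.

\begin{lemma}[Distance oracle~{\cite[Theorem~3.16]{Tho}}]\label{lem:oracle}
Let $\eta\in(0,1]$. A planar digraph with $n$ vertices and integer lengths in $[0,U]$ can be preprocessed in $O(n\eta^{-2}\log^3n\log(nU))$ time so that a value $\tilde\delta(x,y)\in[\delta(x,y),(1+\eta)\delta(x,y)]$ is returned in $O(\eta^{-1}+\log\log(nU))$ time.
\end{lemma}

\subsection{Chain Systems}

A \emph{chain} is a nonempty subset of the vertices of a root-to-vertex path of $T$. We use the separator hierarchy of~\cite{AKMR} in the following form, which is derived in Appendix~\ref{app:chains}. Every node of a rooted tree counts as its own ancestor, and two nodes are \emph{comparable} if one is an ancestor of the other.

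\begin{lemma}[Chain system]\label{lem:chains}
In $O(n\log n)$ time one can partition the vertices of $D$ into chains and arrange the chains as the nodes of a rooted tree of depth $O(\log n)$, so that the two ends of every arc lie in comparable chains.
\end{lemma}

We write $x\preceq y$ if $x$ and $y$ are in the same chain and $x$ is an ancestor of $y$ in $T$. This relation orders each chain linearly. Whenever $x\preceq y$, the tree path from $x$ to $y$ is \emph{free}: its length, winding vector, and label are zero.

\section{Technical Overview}\label{sec:overview}

By Lemmas~\ref{lem:average} and~\ref{lem:duality}, it suffices to find a closed walk $Q$ in $D$ that nearly minimizes $\ell(Q)/f(\nrm{a(Q)})$. The walk need not be simple, since one of its level sets is at least as good. We will show that every directed cycle is matched by a computed closed walk that is hardly longer and whose label is almost as far from zero.

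\paragraph{Why nearby vertices do not help.}
In the undirected case, a cycle can visit a nearby vertex and return along the same path. The detour is cheap and encloses no weight, so a few shared vertices can serve many cycles. In the directed case, an arc of $G$ with no opposite arc gives two opposite dual arcs, one of length zero and one of arbitrary length. The detour may then be far too expensive.

\paragraph{Why distance portals do not suffice.}
For distances, a vertex needs only a few portals on each chain: for each length budget, the earliest vertex it can reach. Any later vertex is then reached for free. In our setting the earliest vertex may be reached with the wrong label. Furthermore, an excursion that leaves a chain and rejoins it further on may be exactly what collects the enclosed weight. Such excursions cannot be discarded, and a cycle may have $\Omega(n)$ of them.

\paragraph{Our approach.}
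The algorithm rests on three facts.
\begin{enumerate}
\item \emph{Joining is a range condition.} A walk ending at $y$ can be continued for free by any walk starting at a vertex $x\succeq y$. Among the possible continuations to a given chain, those that arrive earlier are more useful. A range tree over the starting points therefore supports the search, with each canonical subset thinned out in order of arrival.
\item \emph{The chain tree allows merging in parallel.} We store only walks between comparable chains, and charge each to its end in the deeper chain. Every vertex then deals with $O(\log n)$ chains. Among any three consecutive pieces of a cycle, two can be merged without leaving this family.
\item \emph{Label errors either stay small or can be steered.} Each discarded walk has two stored stand-ins $p$ and $q$. Their labels differ by at most $\eta W$, where $\eta$ is the precision. The label of the discarded walk differs from that of $q$ by at most an $\eta$ fraction of this gap.
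\end{enumerate}

As an illustration of the last fact, take $W=1000$ and $\eta=0.1$. Suppose a cycle has $100$ pieces, each with a gap of $20$ and an error of $2$. Using $q$ everywhere shifts the label by $200$, which is too much. However, changing from $p$ to $q$ one piece at a time moves the label in steps of $20$ over a range of $2000$. One of these mixtures has a label within $10$ of $500$, and so is almost perfectly balanced. The algorithm never searches for the mixture explicitly. It stores both stand-ins, and the mixture is assembled in the later rounds.

\section{The Data Structure}\label{sec:ds}

This section describes how to store a set of walks so that a few of them can stand in for all continuations of a given walk. Fix
\[
R=\lceil\log_{5/4}(2n)\rceil,\qquad \eta=1/\lceil16R/\eps\rceil .
\]
We will use the bounds
\begin{equation}\label{eq:eta}
(1+\eta)^{2R+1}\le e^{\eps/4}\le(1-\eps/4)^{-1},\qquad (1-2\eta)^{2R}\ge1-\eps/4 .
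\end{equation}

A \emph{link} $e$ is a walk in $D$ whose first vertex $\tail(e)$ and last vertex $\head(e)$ lie in comparable chains. If these chains are $X$ and $Y$, its \emph{type} is $(X,Y)$. Every arc is a link. If $\head(e)\preceq\tail(g)$, the \emph{concatenation} $e\cdot g$ consists of $e$, the free path, and $g$. Lengths, winding vectors, and labels add under concatenation. A link is stored in constant space by its ends, length, and label, together with pointers to its two parts if it is a concatenation. All sets of links in this paper have size $N^{O(1)}$, and all links have length $N^{O(1)}$.

A pair of links $(p,q)$ \emph{approximates} a link $e$ if $\ell(p),\ell(q)\le(1+\eta)\ell(e)$ and there are integers $\sigma$ and $\xi$ with
\begin{equation}\label{eq:approx}
a(q)\equiv a(p)+\sigma,\qquad a(e)\equiv a(q)+\xi,\qquad |\sigma|\le\eta W,\qquad |\xi|\le\eta|\sigma| .
\end{equation}
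We allow $p=q$. In particular, $(e,e)$ approximates $e$.

Define $t_0=0$ and $t_{j+1}=\lfloor(1+\eta)t_j\rfloor+1$, and call the integers in $[t_j,t_{j+1})$ a \emph{class}. Two integers in one class differ by at most $\eta$ times the smaller one. The integers up to $N^{O(1)}$ fall into $O(\eta^{-1}\log N)$ classes.

\begin{lemma}[Pruning]\label{lem:prune}
There is a procedure \Prune{} that, given a sequence of $m$ links, selects at most $\Lambda=O(\eta^{-3}\log^2N)$ of them in $O(m\log N)$ time. It assigns to each input link $e$ a pair $(p,q)$ of selected links that approximates $e$, where neither $p$ nor $q$ comes after $e$ in the sequence.
\end{lemma}
\begin{proof}
Regard labels as integers in $[0,W)$. Group the links by the class of their length and by $\lfloor a(e)/(\eta W)\rfloor$. Let $p$ be the first link of a group, and call $a(e)-a(p)$ the \emph{offset} of a link $e$ in that group. Divide the group into subgroups by the sign of the offset and the class of its absolute value. Select the first link of every subgroup. This includes $p$.

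Assign to $e$ the first link $p$ of its group and the first link $q$ of its subgroup. The three lengths lie in one class. Put $\sigma=a(q)-a(p)$ and $\xi=a(e)-a(q)$. Then $|\sigma|\le\eta W$, because $p$ and $q$ share a group. Also $|\xi|\le\eta|\sigma|$, because the offsets of $e$ and $q$ have the same sign and their absolute values share a class.

There are $O(\eta^{-2}\log N)$ groups, each with $O(\eta^{-1}\log N)$ subgroups. Binary search among the classes and a search tree on the groups and subgroups give the time bound.
\end{proof}

\begin{lemma}[Continuation data structure]\label{lem:ds}
A set $F$ of links can be preprocessed in $O(|F|\log^2N)$ time to support the following queries, for a vertex $x$ and a chain $Z$. Each query returns $O(\Lambda\log N)$ links in $O(\Lambda\log N)$ time.
\begin{enumerate}
\item Let $F'$ be the set of links $e\in F$ with $x\preceq\tail(e)$ and $\head(e)\in Z$. The query $\After(x,Z)$ returns a subset of $F'$. For every $e\in F'$, this subset contains a pair $(p,q)$ that approximates $e$ and satisfies $\head(p),\head(q)\preceq\head(e)$.
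\item Let $F''$ be the set of links $e\in F$ with $\head(e)\preceq x$ and $\tail(e)\in Z$. The query $\Before(x,Z)$ returns a subset of $F''$. For every $e\in F''$, this subset contains a pair $(p,q)$ that approximates $e$ and satisfies $\tail(e)\preceq\tail(p),\tail(q)$.
\end{enumerate}
In both cases, $(p,q)$ is the pair assigned to $e$ by a call of \Prune{} made during preprocessing.
\end{lemma}

\paragraph{Construction.}
For each type that occurs in $F$, sort its links by their tails and build a balanced binary tree over this order. The links below a node form its \emph{canonical subset}. Sort each canonical subset by increasing head, apply \Prune, and store the selected links at the node. This tree serves \After. For \Before, build a second tree over the order of the heads, and sort each canonical subset by decreasing tail before pruning it.

\paragraph{Query.}
Let $X$ be the chain of $x$. For $\After(x,Z)$, the set $F'$ is a suffix of the order in the first tree of type $(X,Z)$. Decompose it into $O(\log N)$ canonical subsets and return the links stored at their nodes. For $\Before(x,Z)$, do the same with the prefix $F''$ in the second tree of type $(Z,X)$. If the type does not occur, return the empty set.

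\begin{proof}[Proof of Lemma~\ref{lem:ds}]
Each $e\in F'$ lies in one of the canonical subsets of the decomposition. By Lemma~\ref{lem:prune}, the pair assigned to $e$ there is stored at that node, and neither member has a later head than $e$. All returned links belong to $F'$. The argument for \Before{} is symmetric. Every link lies in $O(\log N)$ canonical subsets, which gives the construction time. Every node stores at most $\Lambda$ links, which gives the query bounds.
\end{proof}

\section{$(1+\eps)$-Approximation Algorithm for Sparse Cuts}\label{sec:algo}

We now use the data structure to assemble closed walks and to prove the main theorem.

\medskip\noindent\textbf{Reminder of Theorem~\ref{thm:sparse}.} \emph{\ThmSparse}

\paragraph{Preprocessing.}
Compute $D$, the trees $T$ and $T^*$, the reduced lengths, the labels, and the chain system. This takes $O(n\log n)$ time.

The \emph{owner} of a link is its end in the deeper chain. If both ends are in one chain, the owner is the tail. The other end is a \emph{portal} of the owner. A set of links is split into \emph{portal lists}, two for each vertex $v$ and each ancestor $Z$ of the chain of $v$. The first list holds the links owned by $v$ as their tail and having their head in $Z$, sorted by increasing head. The second holds the remaining links owned by $v$ that have their tail in $Z$, sorted by decreasing tail. There are $O(n\log n)$ portal lists.

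\paragraph{The algorithm.}
Algorithm~\ref{alg:rounds} starts with the arcs of $D$. In each round it extends every link in both directions to form a set of \emph{candidates}, and then prunes the portal lists of the candidates. Every candidate is a link, because the chains of its ends are both ancestors of a single chain.

\begin{algorithm}[t]
\caption{\texttt{BuildLinks}$(D)$}\label{alg:rounds}
$F_0\gets$ the arcs of $D$\;
\For{$i=0,\dots,R-1$}{
  build the data structure of Lemma~\ref{lem:ds} on $F_i$\;
  $H_i\gets F_i$\;
  \ForEach{$e\in F_i$ and each ancestor $Z$ of the chain of the owner of $e$}{
    add $e\cdot g$ to $H_i$ for every $g\in\After(\head(e),Z)$\;
    add $g\cdot e$ to $H_i$ for every $g\in\Before(\tail(e),Z)$\;
  }
  $F_{i+1}\gets$ the links selected by \Prune{} from the portal lists of $H_i$\;
}
\end{algorithm}

A link $e$ is \emph{closed} if $\head(e)\preceq\tail(e)$. The free path completes it to a closed walk with the same length and winding vector. From each length class we take a closed link $e\in F_R$ that maximizes $\nrm{a(e)}$, if the class has one. For each chosen link we sort $V$ by decreasing $\omega_e$. The output is the best cut among all prefixes of these orderings.

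\begin{lemma}[Running time]\label{lem:time}
Algorithm~\ref{alg:rounds} takes $O(n\Lambda^2\log^5N)$ time and creates $O(n\Lambda^2\log^4N)$ candidates. Afterwards, given integer coefficients $\rho_e$ of magnitude $N^{O(1)}$ for $m$ candidates, the vector $\sum_e\rho_e\omega_e$ can be computed in $O(m+n\Lambda\log^2N)$ time.
\end{lemma}
\begin{proof}
Each portal list keeps at most $\Lambda$ links, so $|F_i|=O(n\Lambda\log n)$. Each link causes $O(\log n)$ queries, so $|H_i|=O(n\Lambda^2\log^3N)$. Sorting and pruning add a factor of $O(\log N)$, and there are $R=O(\log n)$ rounds. A link of $F_i$ is made of at most $2^i$ arcs and some free paths. Hence all lengths and all entries of winding vectors are $N^{O(1)}$.

Every candidate in $H_i$ is a link of $F_i$ or a concatenation of two such links. First pass the given coefficients to these links. Then, for $i=R,\dots,1$, pass the coefficient of each link of $F_i$ to its one or two parts in $F_{i-1}$. This takes $O(m+Rn\Lambda\log n)$ time and leaves a coefficient on each arc. A top-down pass over $T^*$ adds up the corresponding subtree indicators in $O(n)$ time.
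\end{proof}

To prove correctness we follow a cycle through the rounds. A \emph{tour} is a nonempty cyclic sequence of links $\Gamma=(e_1,\dots,e_k)$ with $\head(e_j)\preceq\tail(e_{j+1})$ for all $j$, where $e_{k+1}=e_1$. With the free paths inserted it is a closed walk, whose length, winding vector, and label are the sums over its links. A tour with one link is a closed link.

A link $g$ \emph{fits} a link $e$ if $\tail(e)\preceq\tail(g)$ and $\head(g)\preceq\head(e)$. If any number of links of a tour are replaced by links that fit them, the result is again a tour. A pair $(p,q)$ \emph{represents} $e$ if it approximates $e$ and both members fit $e$.

The next lemma is the heart of the analysis. Its loss does not depend on the number of links.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $\Gamma=(e_1,\dots,e_k)$ be a tour, and let $(p_j,q_j)$ represent $e_j$ for each $j$. Then one can choose $g_j\in\{p_j,q_j\}$ so that the tour $\Gamma'=(g_1,\dots,g_k)$ satisfies
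\[
\ell(\Gamma')\le(1+\eta)\,\ell(\Gamma)\qquad\text{and}\qquad\nrm{a(\Gamma')}\ge(1-2\eta)\,\nrm{a(\Gamma)} .
\]
\end{lemma}
\begin{proof}
Every choice gives a tour that meets the length bound. Let $\sigma_j$ and $\xi_j$ be the integers from~\eqref{eq:approx} for $e_j$. For $I\subseteq\{1,\dots,k\}$, define the integer
\[
b_I=\sum_{j=1}^k a(p_j)+\sum_{j\in I}\sigma_j .
\]
It is congruent to the label of the tour that uses $q_j$ for $j\in I$ and $p_j$ for $j\notin I$. Let $\beta=\max_I\nrm{b_I}$. We must show that $\beta\ge(1-2\eta)\nrm{a(\Gamma)}$.

If $\beta\ge(1-\eta)W/2$, this holds because $\nrm{a(\Gamma)}\le W/2$.

Otherwise, every $b_I$ lies in one of the intervals $[zW-\beta,zW+\beta]$ with $z\in\ZZ$, and consecutive intervals are separated by a gap of $W-2\beta>\eta W$. Adding an index to $I$ changes $b_I$ by at most $\eta W$. Hence all the $b_I$ lie in the same interval as $b_\emptyset$. Comparing $I=\{j:\sigma_j>0\}$ with $I=\{j:\sigma_j<0\}$ gives $\sum_j|\sigma_j|\le2\beta$. Since $a(\Gamma)\equiv b_{\{1,\dots,k\}}+\sum_j\xi_j$, we obtain
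\[
\nrm{a(\Gamma)}\le\beta+\sum_j|\xi_j|\le\beta+\eta\sum_j|\sigma_j|\le(1+2\eta)\beta .
\]
The claim follows from $1/(1+2\eta)\ge1-2\eta$.
\end{proof}

Next we show that each round shortens a tour by a constant factor.

\begin{lemma}[Merging]\label{lem:merge}
Let $\Gamma$ be a tour of $k$ links of $F_i$. One can concatenate disjoint pairs of consecutive links of $\Gamma$ to obtain a tour of at most $\max\{1,4k/5\}$ links, each of which is represented by a pair from $H_i$. More precisely, each concatenation $e\cdot e'$ is represented in one of two ways:
\begin{itemize}
\item by $(e\cdot p,\,e\cdot q)$, where $(p,q)$ was assigned to $e'$ by a call of \Prune; or
\item by $(p\cdot e',\,q\cdot e')$, where $(p,q)$ was assigned to $e$ by a call of \Prune.
\end{itemize}
\end{lemma}
\begin{proof}
A link $e$ that is left unmerged is represented by $(e,e)$, as $F_i\subseteq H_i$. Call two consecutive links $e,e'$ of types $(X,Y)$ and $(Y,Z)$ \emph{mergeable} if $X$ and $Z$ are comparable. In that case $X$, $Y$, and $Z$ are pairwise comparable, so all three are ancestors of the deepest among them.

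Suppose that the deepest is $X$ or $Y$. Then $Z$ is an ancestor of the chain of the owner of $e$, so the algorithm calls $\After(\head(e),Z)$ when it processes $e$. By Lemma~\ref{lem:ds}, the answer contains a pair $(p,q)$ that approximates $e'$ and whose heads are not later than $\head(e')$. The candidates $e\cdot p$ and $e\cdot q$ therefore fit $e\cdot e'$. They approximate it with the same $\sigma$ and $\xi$. If instead the deepest chain is $Z$, then $X$ is an ancestor of the chain of the owner of $e'$. The symmetric argument applies to the call $\Before(\tail(e'),X)$.

It remains to find enough mergeable pairs. For $k=1$ nothing is needed. For $k=2$ the types are $(X,Y)$ and $(Y,X)$, so the two links are mergeable. For $k\ge3$, consider three consecutive links, of types $(X,Y)$, $(Y,Z)$, and $(Z,U)$. If $Z$ is an ancestor of $Y$, then every chain comparable with $Y$ is comparable with $Z$, so the first two links are mergeable. Otherwise $Y$ is an ancestor of $Z$, and by the same reasoning the last two are mergeable. Merging one pair in each of $\lfloor k/3\rfloor$ disjoint triples leaves $k-\lfloor k/3\rfloor\le4k/5$ links.
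\end{proof}

\begin{lemma}[Closed links]\label{lem:closed}
For every directed cycle $Q$ of $D$ there is a closed link $e\in F_R$ with
\[
\ell(e)\le(1+\eta)^{2R}\,\ell(Q)\qquad\text{and}\qquad\nrm{a(e)}\ge(1-2\eta)^{2R}\,\nrm{a(Q)} .
\]
\end{lemma}
\begin{proof}
The arcs of $Q$ form a tour of at most $2n$ links of $F_0$. Given a tour of $k$ links of $F_i$, Lemmas~\ref{lem:merge} and~\ref{lem:exchange} produce a tour of at most $\max\{1,4k/5\}$ links of $H_i$.

By the way portal lists are sorted, each link in a list fits all later links of that list. By Lemma~\ref{lem:prune}, every link of $H_i$ is thus represented by a pair from $F_{i+1}$. A second application of Lemma~\ref{lem:exchange} gives a tour of equally many links of $F_{i+1}$.

After $R$ rounds one link remains, and Lemma~\ref{lem:exchange} has been applied $2R$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
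Let $\Phi$ be the minimum $f$-ratio. Apply part~2 of Lemma~\ref{lem:duality} to an optimal set. By Lemma~\ref{lem:average}, one of the resulting cycles $Q$ has $\nrm{a(Q)}>0$ and $\ell(Q)\le\Phi\, f(\nrm{a(Q)})$.

Take the closed link given by Lemma~\ref{lem:closed}, and let $e$ be the link that the algorithm chooses from its length class. By~\eqref{eq:eta},
\[
\ell(e)\le\frac{\ell(Q)}{1-\eps/4},\qquad \nrm{a(e)}\ge(1-\eps/4)\,\nrm{a(Q)}>0 .
\]
Monotonicity and concavity give $f(\nrm{a(e)})\ge(1-\eps/4)f(\nrm{a(Q)})$. Hence
\[
\frac{\ell(e)}{f(\nrm{a(e)})}\le\frac{\Phi}{(1-\eps/4)^2}\le(1+\eps)\Phi .
\]
By part~1 of Lemma~\ref{lem:duality} and Lemma~\ref{lem:average}, some level set of $e$ has $f$-ratio at most $(1+\eps)\Phi$. This level set is a prefix of the ordering by $\omega_e$, so the algorithm examines it.

There are $O(\eta^{-1}\log N)$ chosen links. For each, Lemma~\ref{lem:time} gives $\omega_e$, and sorting followed by one sweep gives the capacities and weights of all prefixes. This work is dominated by Algorithm~\ref{alg:rounds}. Since $\eta^{-1}=O(\eps^{-1}\log n)$, we have $\Lambda=O(\eps^{-3}\log^5N)$, and the total time is $O(n\eps^{-6}\log^{15}N)$.
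\end{proof}

\paragraph{Extensions.}
The function $f$ is used only in the final sweep. A single run therefore yields $O(\eps^{-1}\log^2N)$ orderings of $V$ whose prefixes contain a $(1+\eps)$-approximate cut for every balance function at once. Besides the objectives of Corollary~\ref{cor:three}, this covers the isoperimetric ratios given by $f(x)=x^\theta$ for $0<\theta<1$.

\section{All-Pairs Two-Way Connectivity}\label{sec:pairs}

The links that \Prune{} discards also carry information. Whenever a replacement destroys a cut between two vertices, the difference between the old and the new link reveals it.

\medskip\noindent\textbf{Reminder of Theorem~\ref{thm:pairs}.} \emph{\ThmPairs}

\paragraph{Preprocessing.}
Run Algorithm~\ref{alg:rounds} with modulus $W=1$, so that all labels are zero. Then \Prune{} keeps the first link of each length class, every assigned pair has $p=q$, and we may take $\Lambda=O(\eta^{-1}\log N)$. Build the oracle of Lemma~\ref{lem:oracle} on $D$ with the reduced lengths.

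A vector $\omega\in\ZZ^V$ \emph{separates} $s$ and $t$ if $\omega(s)\ne\omega(t)$. We create two kinds of \emph{witnesses}, each consisting of a vector, stored implicitly, and a cost.
\begin{itemize}
\item Each closed link $e\in F_R$ gives a witness with vector $\omega_e$ and cost $\ell(e)$.
\item Suppose that a call of \Prune{} assigns $p$ to $e$. The two links have the same type. Let $x$ be the earlier of their tails and $y$ the later of their heads. The pair gives a witness with vector $\omega_e-\omega_p$ and cost $\max\{\ell(e),\ell(p)\}+\tilde\delta(y,x)$.
\end{itemize}

\begin{lemma}[Witnesses]\label{lem:witness}
For distinct $s,t\in V$, some witness separates $s$ and $t$. The least cost of such a witness lies between $\kappa(s,t)$ and $(1+\eta)^{2R}\kappa(s,t)$.
\end{lemma}
\begin{proof}
For the lower bound, let $Q$ be a closed walk whose winding vector separates $s$ and $t$. One of its level sets contains exactly one of the two vertices, so $\kappa(s,t)\le\ell(Q)$ by Lemma~\ref{lem:duality}. This handles witnesses of the first kind.

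For a witness of the second kind, extend $e$ and $p$ by free paths to walks from $x$ to $y$. Close both with the same shortest path from $y$ to $x$. Neither closed walk is longer than the cost of the witness, and their winding vectors differ by $\omega_e-\omega_p$. If this difference separates $s$ and $t$, then so does one of the two winding vectors.

For the upper bound, apply part~2 of Lemma~\ref{lem:duality} to a set that attains $\kappa(s,t)$. One of the resulting cycles has a separating winding vector and length at most $\kappa(s,t)$. Follow this cycle through the rounds as in the proof of Lemma~\ref{lem:closed}. Concatenations do not change the length or the winding vector of the tour. Apart from them, the tour undergoes $2R$ batches of replacements, two in each round. Each batch replaces some links $e$ by links $p$ assigned to them by \Prune, and increases the length by a factor of at most $1+\eta$. If the final closed link separates $s$ and $t$, it is the required witness.

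Otherwise, let $\Gamma$ be the tour just before the first batch after which $s$ and $t$ are no longer separated. For some replacement of $e$ by $p$ in this batch, $\omega_e-\omega_p$ separates $s$ and $t$. Let $x$ and $y$ be the vertices in the definition of its witness. We claim that the rest of $\Gamma$, extended by free paths, is a walk from $y$ to $x$. There are three cases.
\begin{itemize}
\item If $p$ comes from a portal list, it fits $e$. Then $x=\tail(e)$ and $y=\head(e)$.
\item If $p$ comes from \After, then $y=\head(e)$. The query vertex is the head of the link preceding $e$ in $\Gamma$, and it is not later than either tail.
\item If $p$ comes from \Before, then $x=\tail(e)$. The query vertex is the tail of the link following $e$ in $\Gamma$, and it is not earlier than either head.
\end{itemize}
This proves the claim, so $\delta(y,x)\le\ell(\Gamma)-\ell(e)$. The cost of the witness is therefore at most $(1+\eta)\ell(\Gamma)$. At most $2R-1$ batches precede $\Gamma$, which gives the bound.
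\end{proof}

\paragraph{The algorithm.}
Give each witness an independent uniform coefficient from $\{1,\dots,N^3\}$. For each class $j$, let $\Omega_j\in\ZZ^V$ be the resulting linear combination of the vectors of the witnesses whose cost is in $[t_j,t_{j+1})$. Sort the vertices lexicographically by their \emph{signatures} $(\Omega_0(v),\Omega_1(v),\dots)$, and call the order $v_1,\dots,v_n$. If the signatures of $v_i$ and $v_{i+1}$ first differ in coordinate $j$, set $h_i=t_{j+1}-1$. If they are equal, set $h_i=\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Fix distinct $s,t\in V$, and let $j$ be the class of the least cost of a witness that separates them. Their signatures agree in all coordinates before $j$. Fix all coefficients except that of one separating witness in class $j$. At most one value of this coefficient makes $\Omega_j(s)=\Omega_j(t)$. So, with probability at least $1-n^2/N^3\ge1-1/N$, the signatures of every pair first differ exactly in the class $j$ of that pair.

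In a lexicographic order, the first coordinate in which two signatures differ is the smallest such coordinate over the consecutive pairs between them. The minimum of $h$ between $s$ and $t$ is thus $t_{j+1}-1$. By Lemma~\ref{lem:witness} and~\eqref{eq:eta},
\[
\kappa(s,t)\le t_{j+1}-1\le(1+\eta)^{2R+1}\kappa(s,t)\le(1+\eps)\,\kappa(s,t).
\]

For the running time, recall that now $\Lambda=O(\eps^{-1}\log^2N)$. There are $O(n\Lambda^2\log^4N)$ witnesses, and each needs at most one oracle query, which takes $O(\eps^{-1}\log N)$ time. These queries cost $O(n\eps^{-3}\log^9N)$ in total. The same bound covers Algorithm~\ref{alg:rounds}, the construction of the oracle, the $O(\eps^{-1}\log^2N)$ vectors $\Omega_j$ computed by Lemma~\ref{lem:time}, and the sorting.
\end{proof}

\section*{AI Statement}
This manuscript, including its proofs, was written by an AI system. It has not been refereed.

\appendix

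\section{From the Separator Hierarchy to Chains}\label{app:chains}

We derive Lemma~\ref{lem:chains} from the active-set hierarchy that underlies the in-out separator system of An et al. Their construction provides the following.

\begin{lemma}[Active-set hierarchy~{\cite[Appendix~A]{AKMR}}]\label{lem:hierarchy}
Let $D$ be a strongly connected planar digraph with $n$ vertices, and let $T$ be a shortest-path tree of $D$. In $O(n\log n)$ time one can compute a rooted tree $\mathcal H$ with $O(n)$ nodes and depth $O(\log n)$. Every node $\tau$ comes with a set $A_\tau$ of vertices, the ends of three root paths of $T$, and the set $B_\tau$ of the vertices of $A_\tau$ on these paths. The following hold.
\begin{enumerate}
\item The set of the root of $\mathcal H$ contains all vertices.
\item The sets of the children of $\tau$ partition $A_\tau\setminus B_\tau$. In particular, $A_\tau=B_\tau$ at a leaf.
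\item No arc joins the sets of two different children of $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:chains}]
By the first two properties, the sets $B_\tau$ partition the vertices of $D$. Assign each vertex of $B_\tau$ to the first of the three paths of $\tau$ that contains it. This splits $B_\tau$ into at most three chains. With preorder intervals of $T$, the assignment takes constant time per vertex. Sorting the chains by depth in $T$ takes $O(n\log n)$ time in total.

Replace each node $\tau$ of $\mathcal H$ by a path formed by its chains, with the children of $\tau$ attached below the last chain. If $B_\tau$ is empty, attach the children to the parent of $\tau$ instead. This does not happen at the root, whose set $B_\tau$ contains $r$. The depth remains $O(\log n)$.

Consider an arc, and let $\tau$ be the deepest node whose set $A_\tau$ contains both of its ends. If neither end were in $B_\tau$, the ends would lie in the sets of two different children, contradicting the third property. So one end is in $B_\tau$, and the other is in $B_{\tau'}$ for a node $\tau'$ that has $\tau$ as an ancestor. Their chains are comparable.
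\end{proof}

\section{Cuts and Closed Walks}\label{app:duality}

\begin{proof}[Proof of Lemma~\ref{lem:duality}]
Consider a multiset of arcs of $D$ that contains $(u,v)^*$ exactly $\mu(u,v)$ times, and put $g(u,v)=\mu(u,v)-\mu(v,u)$. Traverse the boundary of a face with the face on the left. The sum of $g$ over the traversed darts equals the in-degree minus the out-degree of that face in the multiset.

The face boundaries of a connected plane graph generate its cycle space. Hence the multiset is balanced at every face if and only if there is a function $\omega\colon V\to\ZZ$ with
\begin{equation}\label{eq:potential}
g(u,v)=\omega(u)-\omega(v)\qquad\text{for every dart }(u,v).
\end{equation}
Suppose that this is the case, and add up the vectors assigned to the arcs of the multiset. The entry of the sum at a vertex $z$ is the sum of $g$ along the path from $z$ to $v_0$ in $T^*$, which is $\omega(z)-\omega(v_0)$.

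For part~1, the arcs of $Q$ form a balanced multiset, so~\eqref{eq:potential} holds with $\omega=\omega_Q$. A dart $(u,v)$ leaves exactly $\max\{0,g(u,v)\}\le\mu(u,v)$ level sets. Reduced lengths preserve the length of $Q$, so
\[
\sum_i c(S_i)\le\sum_{(u,v)}c(u,v)\,\mu(u,v)=\ell(Q).
\]
A vertex $v$ lies in exactly $\omega_Q(v)-\min\omega_Q$ level sets. Therefore
\[
\sum_i w(S_i)=\sum_v w(v)\,\omega_Q(v)-W\min\omega_Q\equiv a(Q).
\]

For part~2, take the duals of all darts that leave $S$. They satisfy~\eqref{eq:potential} with $\omega=\mathbf 1_S$, so they form a balanced set of arcs and decompose into directed cycles. The lengths of these cycles add up to $c(S)$, and their winding vectors add up to $\mathbf 1_S$ minus the constant $\mathbf 1_S(v_0)$. A constant vector contributes a multiple of $W$ to the label, which gives the last assertion.
\end{proof}

\end{document}
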